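\documentclass{amsart}
\usepackage{amssymb, enumerate, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\GL{\operatorname{GL}}
\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Tor{\operatorname{Tor}}
\def\Map{\operatorname{Map}}
\def\Spec{\operatorname{Spec}}
\def\Sym{\operatorname{Sym}}
\def\codim{\operatorname{codim}}
\def\perf{\mathrm{perf}}
\def\Lotimes{\otimes^{\mathbf{L}}}
\def\RG{\mathbf{R}\Gamma}
\def\fraka{\mathfrak{a}}
\def\frakm{\mathfrak{m}}
\def\frakn{\mathfrak{n}}
\def\frakp{\mathfrak{p}}
\def\frakq{\mathfrak{q}}
\def\frakr{\mathfrak{r}}
\def\FFp{\mathbb{F}_{\!p}}
\def\ZZ{\mathbb{Z}}

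\begin{document}
\title[Differential operators on invariant rings of finite groups]{Simplicity of rings of differential operators\\ for invariant rings of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite subgroup of $\GL(V)$, over a perfect field $k$ of characteristic $p>0$, and let $W$ be the subgroup generated by its pseudoreflections. We prove that $k[V]^G$ is a simple module over its ring of differential operators if and only if $p$ does not divide $[G:W]$ and certain simplicial complexes, built from the stabilizers in $W$, have no mod $p$ cohomology in low degrees. The ring of differential operators is itself simple if and only if, in addition, $k[V]^W$ is Cohen-Macaulay; in that case $k[V]^G$ has finite Frobenius representation type. The proofs rest on a Chevalley-Shephard-Todd theorem that holds up to Frobenius for all finite groups, and on a modular version of Steinberg's fixed point theorem.
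\end{abstract}
\maketitle

\section{Introduction}

In characteristic zero, the differential operators on the invariant ring of a finite group form a simple ring; this goes back to Kantor and Levasseur \cite{Kantor, Levasseur}. Smith and Van den Bergh took up the simplicity problem in characteristic $p>0$, and introduced finite Frobenius representation type (FFRT) for this purpose. They proved that the ring of differential operators $D(R)$ is simple when $R$ is a graded direct summand of a polynomial ring over a perfect field \cite[Theorem~1.3]{SVdB}. This covers finite groups of order prime to $p$.

Their argument uses both $F$-regularity and FFRT, and neither is available for a general modular group: Hashimoto and Singh found an invariant ring without FFRT, as well as invariant rings with FFRT that are not even $F$-pure \cite[Theorem~3.1, Example~5.2]{HS}. There is also the weaker property that $R$ be \emph{$D$-simple}, i.e., a simple $D(R)$-module. For $F$-pure rings it is equivalent to strong $F$-regularity \cite{Smith}, but that result says nothing about the remaining invariant rings. We characterize both kinds of simplicity for all finite groups.

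Let $V$ be a finite dimensional vector space over a perfect field $k$ of characteristic $p>0$, and let $G$ be a finite subgroup of $\GL(V)$. A \emph{parabolic subgroup} of $G$ is the pointwise stabilizer of a subspace of $V$. For a parabolic subgroup $P$, let $\Sigma(P)$ be the simplicial complex whose faces are the subsets of $P$ that lie in a coset of some parabolic subgroup $Q\subsetneq P$. We say that $G$ is \emph{$p$-spherical} if each parabolic subgroup $P$ satisfies
\[
\widetilde H^j(\Sigma(P),\FFp)=0\qquad\text{ for all }\ j\le\codim V^P-2.
\]
The conditions with $j\le 0$ say precisely that all parabolic subgroups are generated by pseudoreflections.

\begin{theorem}
\label{theorem:main}
Set $S:=k[V]=\Sym V^*$ and $R:=S^G$, and let $W$ be the subgroup generated by the pseudoreflections in $G$. Then:
\begin{enumerate}[\quad\rm(1)]
\item $R$ is $D$-simple if and only if $p\nmid[G:W]$ and $W$ is $p$-spherical.
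\item $D(R)$ is a simple ring if and only if $p\nmid[G:W]$, the group $W$ is $p$-spherical, and $S^W$ is Cohen-Macaulay.
\item $D(R)$ is a simple ring if and only if, for $e\gg0$, the $R$-module $R^{1/p^e}$ is a summand of a finite direct sum of copies of $S$. In particular, if $D(R)$ is simple, then $R$ has FFRT.
\end{enumerate}
\end{theorem}

Thus $D$-simplicity depends only on the group, its parabolic subgroups, and the dimensions of their fixed spaces. Neither the higher cohomology in (1) nor the Cohen-Macaulay condition in (2) can be omitted; see Examples~\ref{example:higher} and~\ref{example:not:CM}. Part (3) reverses the implication in \cite{SVdB}: for invariant rings of finite groups, FFRT is necessary for simplicity. By Hashimoto and Symonds \cite{Hashimoto:Symonds}, summands of $S$ always account for almost all of $R^{1/p^e}$ as $e$ grows, and (3) says that $D(R)$ is simple exactly when they eventually account for all of it.

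The main step is a form of the Chevalley-Shephard-Todd theorem. The ring $R$ is polynomial if and only if $S$ is flat over $R$. This forces $G$ to be generated by pseudoreflections \cite{Serre}, but in the modular case the converse fails, even if all parabolic subgroups are so generated, as Kac had proposed to assume \cite[Remark~3]{KW}. After passing to the perfections $R_\perf\subseteq S_\perf$, there is an exact group-theoretic criterion:

\begin{theorem}
\label{theorem:CST}
With notation as above, the following are equivalent:
\begin{enumerate}[\quad\rm(1)]
\item $S_\perf$ is flat over $R_\perf$.
\item $G$ is generated by pseudoreflections, and $R$ is $D$-simple.
\item $G$ is generated by pseudoreflections, and $R$ is $F$-nilpotent.
\item $G$ is $p$-spherical.
\end{enumerate}
\end{theorem}

The proof is an induction over stabilizers. In characteristic zero, the stabilizers in a reflection group are again reflection groups by Steinberg's theorem \cite{Steinberg}. This fails for modular groups, and we show that the failure is confined to the prime $p$:

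\begin{theorem}
\label{theorem:stabilizers}
Suppose $G$ is generated by pseudoreflections. Then, in each parabolic subgroup of $G$, the pseudoreflections generate a subgroup whose index is a power of $p$.
\end{theorem}

Apart from the statements about $\Sigma(P)$, we prove these results also for nonlinear actions on regular local rings, and so for wild quotient singularities in general.

The earlier work closest to Theorem~\ref{theorem:CST} concerns polynomial invariants. Kemper and Malle classified the irreducible groups with $R$ polynomial \cite{KM}. Broer conjectured that $R$ is polynomial whenever it is a direct summand of $S$ and $G$ is generated by pseudoreflections, and proved this for irreducible groups \cite{Broer}. Recently, Chen proved it for $p$-groups, along with the stabilizer criterion conjectured by Kemper and Malle \cite{Chen}. The equivalence of (1) and (2) in Theorem~\ref{theorem:CST} is an analogue of Broer's conjecture for a larger class of rings, which need be neither $F$-pure nor Cohen-Macaulay. The relation between the topology of stabilizers and the local cohomology of the graph of the action is due to Dufresne and Jeffries \cite{DJ}, building on \cite{AGZ}; they used it to bound the number of separating invariants from below.

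In \S\ref{section:preliminaries} we reduce the question of $D$-simplicity to groups generated by pseudoreflections. Theorem~\ref{theorem:stabilizers} is proved in \S\ref{section:stabilizers}, and Theorem~\ref{theorem:CST} in \S\ref{section:flat} and \S\ref{section:cosets}. The proof of Theorem~\ref{theorem:main} is completed in \S\ref{section:simple}, and \S\ref{section:examples} contains examples.

\section{Preliminaries}
\label{section:preliminaries}

All rings have characteristic $p>0$, and $q$ denotes a power of $p$. Complexes are indexed cohomologically.

\subsection*{The setting}
Throughout, $G$ is a finite group of automorphisms of a ring $S$, and $R:=S^G$. We are in one of two cases:
\begin{itemize}
\item \emph{The linear case:} $S=k[V]$ with $k$ perfect, $G\subset\GL(V)$, and $\frakn$ is the homogeneous maximal ideal of $S$.
\item \emph{The local case:} $(S,\frakn)$ is an $F$-finite regular local ring that is module-finite over~$R$, and $G$ acts trivially on $S/\frakn$.
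\end{itemize}
In both cases $S$ is a UFD, $S^{1/q}$ is a finite free $S$-module, and $R$ is an $F$-finite normal domain. For each nonzero $c\in S$ and all large $q$, some $S$-linear map $S^{1/q}\to S$ sends $c^{1/q}$ to $1$.

\subsection*{Inertia groups}
For a prime $\frakq$ of $S$, set $G_\frakq:=\{g\in G\mid (g-1)S\subseteq\frakq\}$. A \emph{pseudoreflection} is a nonidentity element of $G_\frakr$ for some height one prime $\frakr$. Let $W_\frakq$ be the normal subgroup of $G_\frakq$ generated by the $G_\frakr$ with $\frakr\subseteq\frakq$ of height one, and set $W:=W_\frakn$. In the linear case, these are the usual pseudoreflections, the groups $G_\frakq$ are the parabolic subgroups, and $W_\frakq$ is generated by the pseudoreflections in $G_\frakq$.

Set $\frakp:=\frakq\cap R$, and let $\widetilde R\subseteq\widetilde S$ be the strict henselizations of $R_\frakp\subseteq S_\frakq$. Then
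\[
\widetilde R=\widetilde S^{\,G_\frakq}\qquad\text{ and }\qquad S\otimes_R\widetilde R\ \cong\ \textstyle\prod_{G/G_\frakq}\widetilde S,
\]
and a prime of $\widetilde S$ has the same inertia group as its contraction to $S$; see \cite[Chapter~X]{Raynaud}. The pair $(\widetilde S,G_\frakq)$ belongs to the local case. We refer to this as \emph{henselizing at $\frakq$}. Perfection commutes with the ind-\'etale base change $R\to\widetilde R$.

\subsection*{Perfect rings}
A ring is \emph{perfect} if its Frobenius map is bijective; such a ring is reduced.

\begin{lemma}
\label{lemma:perfect}
Let $A$ be a perfect ring.
\begin{enumerate}[\quad\rm(1)]
\item If $A_1,A_2$ are perfect $A$-algebras, then so is $A_1\otimes_AA_2$, and $\Tor^A_j(A_1,A_2)=0$ for $j\ge1$.
\item If $A$ is a domain, and $\fraka$ is the radical of an ideal with $c$ generators, then $A/\fraka$ has flat dimension at most $c$.
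\item If $\fraka_1,\dots,\fraka_m$ are radical ideals with intersection zero, then the \v Cech complex
\[
0\to A\to\bigoplus_iA/\fraka_i\to\bigoplus_{i<j}A/(\fraka_i+\fraka_j)\to\cdots
\]
is exact.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), see \cite[Lemma~3.16]{BS}. The radical of $fA$ is the flat ideal $\bigcup_qf^{1/q}A$. By (1), the ring $A/\fraka$ is a derived tensor product of $c$ quotients by such ideals, which gives (2).

The complex in (3) is the tensor product of the complexes $A\to A/\fraka_i$, so by (1) it computes $\fraka_1\Lotimes\cdots\Lotimes\fraka_m$. For any two radical ideals, the same description gives $\fraka\Lotimes\fraka'\cong\fraka\cap\fraka'$. By induction, the complex computes $\bigcap\fraka_i=0$.
\end{proof}

For the rest of the paper, set
\[
A:=R_\perf=\bigcup_qR^{1/q},\qquad B:=S_\perf,\qquad C:=B\otimes_AB,
\]
where $C$ is a $B$-module via the first factor. The ring $B$ is faithfully flat over $S$. Being a union of regular rings of dimension $\dim S$, it has weak global dimension at most $\dim S$. The geometric fibers of $\Spec S\to\Spec R$ are $G$-orbits, so $\Spec C$ is the union of the graphs of the elements of $G$. As $C$ is reduced, we obtain an embedding
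\[
C\subseteq\Map(G,B),\qquad a\otimes b\ \longmapsto\ \big(h\mapsto a\,h(b)\big).
\]
For each prime $\frakq$ of $S$, the elements $z$ of $C$ satisfy
\begin{equation}
\label{equation:congruence}
z(gh)\equiv z(h)\mod\sqrt{\frakq B}\qquad\text{ for all }g\in G_\frakq\text{ and }h\in G.
\end{equation}

\subsection*{$F$-nilpotent rings}
Following \cite{ST}, a local ring of dimension $d$ is \emph{$F$-nilpotent} if Frobenius is nilpotent on its local cohomology in degrees below $d$, and on the tight closure of zero in degree $d$. We call $R$ $F$-nilpotent if each $R_\frakp$ is. Since $S$ is a regular finite extension of~$R$, these submodules are the kernels of the maps $H^j_\frakp(R_\frakp)\to H^j_\frakp(S_\frakp)$. Hence $R$ is $F$-nilpotent if and only if
\[
H^j_\frakp(A_\frakp)\to H^j_\frakp(B_\frakp)\quad\text{ is injective for all $j$ and all $\frakp\in\Spec R$}.
\]
This is the only form of the definition that we use. By flat base change, the injectivity at $\frakq\cap R$ persists after henselizing at $\frakq$.

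\subsection*{Differential operators}
One has
\[
D(R)\ =\ \bigcup_q\End_{R^q}(R),
\]
which in the linear case is the ring of $k$-linear differential operators \cite[Theorem~1.4.9]{Yekutieli}. Taking roots identifies $\End_{R^q}(R)$ with $\End_R(R^{1/q})$. The ring $R$ is $D$-simple if and only if each nonzero element can be sent to $1$ by a differential operator.

A nonzero two-sided ideal of $D(R)$ contains a nonzero element of $R$, since commutators with elements of $R$ lower the order. The same applies to $S$. For nonzero $c\in S$ and large~$q$, multiplication by $c^{1/q}$ generates the unit ideal of the matrix ring $\End_S(S^{1/q})$, so $D(S)$ is simple.

\begin{lemma}
\label{lemma:psi}
The ring $R$ is $D$-simple if and only if, for some $q$, there is an $R$-linear map $\psi\colon S\to R^{1/q}$ with $\psi(1)=1$. Consequently,
\[
B\text{ is flat over }A\quad\implies\quad R\text{ is $D$-simple}\quad\implies\quad R\text{ is $F$-nilpotent}.
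\]
\end{lemma}

\begin{proof}
Choose an $R$-linear map $t\colon S\to R$ with $t(1)\neq0$. If $R$ is $D$-simple, there exists $\delta\in\End_{R^q}(R)$ with $\delta t(1)=1$. Taking $q$th roots turns $\delta t$ into an $R$-linear map $S^{1/q}\to R^{1/q}$, whose restriction to $S$ serves as $\psi$. Conversely, given $\psi$ and nonzero $c\in R$, choose $q'\ge q$ and an $S$-linear map $S^{1/q'}\to S$ sending $c^{1/q'}$ to $1$. The composition
\[
R^{1/q'}\subseteq S^{1/q'}\to S\xrightarrow{\ \psi\ }R^{1/q}\subseteq R^{1/q'}
\]
is $R$-linear, and sends $c^{1/q'}$ to $1$.

If $A\to B$ is flat, it is faithfully flat and hence pure. Then $A\to S\otimes_RA$ is pure with finitely presented cokernel, so it splits. The resulting map $S\to A$ has image in some $R^{1/q}$, and gives $\psi$. Lastly, if $\psi$ exists, then the inclusion $R\subseteq A$ factors $R$-linearly through $S$; taking roots, each $R^{1/q'}\subseteq A$ factors through $S^{1/q'}$. Hence $A\to B$ is injective on local cohomology.
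\end{proof}

\subsection*{Reduction to reflection groups}
Set $R':=S^W$. The group $G/W$ acts on $R'$ with trivial inertia in codimension one, so $\Spec R'\to\Spec R$ is an \'etale $G/W$-torsor in codimension one. With $(-)^{**}$ denoting the reflexive hull, this gives isomorphisms of $R'$-modules
\begin{equation}
\label{equation:etale}
(R'\otimes_RR^{1/q})^{**}\cong {R'}^{1/q}\qquad\text{ and }\qquad(R'\otimes_RS)^{**}\cong S^{\oplus[G:W]}.
\end{equation}

\begin{lemma}
\label{lemma:reduction}
The ring $R$ is $D$-simple if and only if $p\nmid[G:W]$ and $S^W$ is $D$-simple.
\end{lemma}

\begin{proof}
By \eqref{equation:etale}, each differential operator on $R$ extends to one on $R'$ that commutes with $G/W$. Suppose $R$ is $D$-simple. Each nonzero element of $R'$ has a nonzero multiple in $R$, so $R'$ is $D$-simple. The image of the trace $R'\to R$ is a nonzero $D(R)$-stable ideal, so it contains $1$. Modulo $\frakn$, the trace is multiplication by $[G:W]$, so $p\nmid[G:W]$.

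For the converse, compose a map $S\to{R'}^{1/q}$ as in Lemma~\ref{lemma:psi} with the average over $G/W$.
\end{proof}

\section{Stabilizers in modular reflection groups}
\label{section:stabilizers}

Theorem~\ref{theorem:stabilizers} is the linear case of the following. The operators $(s-1)/\ell$ in the proof are those of Chevalley \cite{Chevalley}; letting them act on a module induced from $R$ follows Serre's homological argument, cf.~\cite{Serre, Chen}.

\begin{theorem}
\label{theorem:steinberg}
If $G$ is generated by pseudoreflections, then $G_\frakq/W_\frakq$ is a $p$-group for each prime $\frakq$ of $S$.
\end{theorem}

Let $L$ be the fraction field of $S$, and identify $L\otimes_RS$ with $\Map(G,L)$ as before. If $\frakp$ is a height one prime of $R$, then $S_\frakp$ is free over $R_\frakp$, so $(S\otimes_RS)_\frakp$ embeds in $\Map(G,L)$. Set
\[
Z:=\bigcap_\frakp(S\otimes_RS)_\frakp\ =\ \bigcap_\frakr\,(S_\frakr\otimes_RS)\ \subseteq\ \Map(G,S),
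\]
where $\frakp$ and $\frakr$ run over the height one primes of $R$ and $S$ respectively. This is a finitely generated $S$-module, and it is graded in the linear case.

\begin{lemma}
\label{lemma:idempotent}
Let $\varepsilon\in\Map(G,L)$ be the characteristic function of $W_\frakq$. Then $\varepsilon\in S_\frakr\otimes_RS$ for each height one prime $\frakr$ with $G_\frakr\subseteq W_\frakq$, and $u\varepsilon\in Z$ for some $u\in S\smallsetminus\frakq$.
\end{lemma}

\begin{proof}
The spectrum of $S_\frakr\otimes_RS$ is the union of the graphs of the elements of $G$, and the graphs of $h$ and $h'$ meet only if $h'h^{-1}\in G_\frakr$. If $G_\frakr\subseteq W_\frakq$, the graphs indexed by $W_\frakq$ therefore form an open and closed subset, and $\varepsilon$ is its idempotent. This applies to each $\frakr\subseteq\frakq$. Now take any nonzero $u\in S$ with $u\varepsilon\in Z$, and delete those prime factors of $u$ that lie in $\frakq$.
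\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:steinberg}]
Each $R$-linear endomorphism of $S$ acts on $Z$ through the first tensor factor. For $g\in G$, this action is semilinear over $S$, and is given by
\[
(gz)(h)=g\big(z(g^{-1}h)\big).
\]
If $s$ is a pseudoreflection, then $(s-1)S\subseteq\ell S$ for some nonzero $\ell\in\frakn$, and $(s-1)/\ell$ is an $R$-linear endomorphism of $S$. Hence $(s-1)Z\subseteq\frakn Z$. Since such elements generate $G$, the group acts trivially on $Z/\frakn Z$.

Let $g\in G_\frakq$ have order prime to $p$. Averaging over $\langle g\rangle$ gives $Z=Z^g+\frakn Z$, so $Z^g$ generates $Z$ over $S$ by Nakayama's lemma. Each $z\in Z^g$ satisfies
\[
z(g)\ =\ g(z(1))\ \equiv\ z(1)\mod\frakq.
\]
The condition $z(g)\equiv z(1)$ is $S$-linear, so it holds for all $z\in Z$. Taking $z=u\varepsilon$ as in Lemma~\ref{lemma:idempotent} gives $\varepsilon(g)\neq0$, i.e., $g\in W_\frakq$. Thus $W_\frakq$ contains each element of $G_\frakq$ of order prime to $p$.
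\end{proof}

\section{The Chevalley-Shephard-Todd theorem up to Frobenius}
\label{section:flat}

\begin{theorem}
\label{theorem:flat}
In both the linear and the local case, the following are equivalent:
\begin{enumerate}[\quad\rm(1)]
\item $B$ is flat over $A$.
\item $G$ is generated by pseudoreflections, and $R$ is $D$-simple.
\item $G$ is generated by pseudoreflections, and $R$ is $F$-nilpotent.
\item $C=B\otimes_AB$ is flat over $B$.
\end{enumerate}
\end{theorem}

\begin{lemma}
\label{lemma:artin:schreier}
If condition {\rm(3)} holds, then $G_\frakq=W_\frakq$ for each prime $\frakq$ of $S$.
\end{lemma}

\begin{proof}
Let $\frakq$ be minimal with $G_\frakq\neq W_\frakq$; it has height at least two. By Theorem~\ref{theorem:steinberg}, there is a surjection $\chi\colon G_\frakq\to\ZZ/p\ZZ$ that kills $W_\frakq$. By minimality, $\chi$ kills $G_\frakr$ for each $\frakr\subsetneq\frakq$.

Henselize at $\frakq$, and let $\frakp$ and $U$ be the maximal ideal and the punctured spectrum of~$R$. Then $S^{\ker\chi}$ defines a $\ZZ/p\ZZ$-torsor over $U$ that is connected, hence nontrivial, and that becomes trivial over $S$. The map $x\mapsto x^p-x$ is surjective on the strictly henselian ring $R=\Gamma(U,\mathcal O_U)$, so the Artin-Schreier sequence gives an injection
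\[
H^1_{\text{\rm\'et}}(U,\ZZ/p\ZZ)\ \to\ H^1(U,\mathcal O_U)=H^2_\frakp(R).
\]
The torsor thus yields a nonzero element of $H^2_\frakp(R)$ that is fixed by Frobenius and vanishes in $H^2_\frakp(S)$. It is nonzero in $H^2_\frakp(A)$ and zero in $H^2_\frakp(B)$, a contradiction.
\end{proof}

In the next three lemmas we assume:
\begin{itemize}
\item[$(\dagger)$] We are in the local case, $R$ is strictly henselian of dimension $n\ge2$, and $B$ is flat over $A$ at each point of the punctured spectrum $U$.
\end{itemize}
Let $\frakm$ be the maximal ideal of $A$, and $\kappa:=A/\frakm$. Local cohomology $\RG_\frakm$ is computed by the \v Cech complex on a system of parameters of $R$. The residue extension of $R\subseteq S$ is purely inseparable, so $B$ also has residue field $\kappa$. Set $K:=B/A$. Lemma~\ref{lemma:perfect} gives
\[
\kappa\Lotimes_AB=\kappa,\qquad\kappa\Lotimes_A\kappa=\kappa,\qquad\kappa\Lotimes_AK=0,
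\]
and shows that $\kappa$ has flat dimension at most $n$. In particular, $\Tor^A_j(\kappa,M)=\Tor^B_j(\kappa,M)$ for each $B$-module $M$. For $r\ge1$, set
\[
K_r:=K\Lotimes_A\cdots\Lotimes_AK\quad(r\text{ factors}),\qquad N_r:=B\Lotimes_AK_r,
\]
so that there are exact triangles
\begin{equation}
\label{equation:triangle}
K_r\to N_r\to K_{r+1}\to K_r[1].
\end{equation}
Since $B\Lotimes_AB=C$ and $B\to C$ splits, $N:=N_1$ is a module, and $C\cong B\oplus N$. The complex $N_r$ is the $r$th derived tensor power of $N$ over $B$.

Nakayama's lemma cannot be used to test flatness, since $\frakm=\frakm^2$. Instead we use an argument familiar from almost ring theory \cite{GR} to show that the obstructions are $\kappa$-vector spaces, and then move them along the triangles \eqref{equation:triangle} until they vanish for degree reasons.

\begin{lemma}
\label{lemma:almost}
Assume $(\dagger)$. Let $M$ be an $A$-module, $r\ge1$, and $X:=M\Lotimes_AK_r$. Then:
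\begin{enumerate}[\quad\rm(1)]
\item The ideal $\frakm$ kills $\Tor^A_j(M,B)$ and $H^{-j}(X)$ for $j\ge1$.
\item One has $X\Lotimes_AK\cong H^0(X)\Lotimes_AK$.
\item For $j\ge1$, one has $H^{-j}(X)\cong\Tor^A_{j+1}(\kappa,H^0(X))$. This is zero if $j\ge n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $K$ is the direct limit of the finitely presented $A$-modules
\[
(S^{1/q}/R^{1/q})\otimes_{R^{1/q}}A;
\]
let $\iota_q$ be the map from this module to $K$. Let $f$ be a nonunit of $R$. Since $A_f\to B_f$ is faithfully flat, $K_f$ is flat, so the localization of $\iota_1$ factors through a finite free $A_f$-module. Clearing denominators, $f^m\iota_1$ factors through a finite free $A$-module for some $m$. Frobenius is bijective on $A$ and on $K$, so $f^{m/q}\iota_q$ has such a factorization for each $q$. For $j\ge1$, an element of $\Tor_j^A(M,K)$ is in the image of $\Tor_j^A(M,\iota_q)$ for all large $q$, and hence is killed by $f^{m/q}$ for all large $q$. Therefore $\frakm$ kills $\Tor^A_j(M,K)$, and also its submodule $\Tor^A_j(M,B)$. This proves (1) for $r=1$.

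Suppose (1) holds for $r$. Then the cohomology modules of $\tau^{<0}X$ are $\kappa$-vector spaces, so $(\tau^{<0}X)\Lotimes_AK=0$. This gives (2) for $r$, and hence (1) for $r+1$.

For (3), use $\kappa\Lotimes_A\kappa=\kappa$ and $\kappa\Lotimes_AX=0$ to obtain
\[
\tau^{<0}X\ \cong\ \kappa\Lotimes_A\tau^{<0}X\ \cong\ \kappa\Lotimes_AH^0(X)[-1].\qedhere
\]
\end{proof}

\begin{lemma}
\label{lemma:descent}
Assume $(\dagger)$. If $C$ is flat over $B$, then $B$ is flat over $A$.
\end{lemma}

\begin{proof}
Each $N_r$ is a flat $B$-module with $\kappa\otimes_BN_r=0$. Let $M$ be an $A$-module. By Lemma~\ref{lemma:almost}\,(1), the complex
\[
M\Lotimes_AN_r\ =\ (M\Lotimes_AB)\otimes_BN_r
\]
has cohomology only in degree zero. By \eqref{equation:triangle}, the maps
\[
H^{-r-1}(M\Lotimes_AK_{r+1})\to H^{-r}(M\Lotimes_AK_r)
\]
are then surjective for $r\ge1$. Thus $\Tor^A_1(M,K)$ is a quotient of $H^{-n}(M\Lotimes_AK_n)$, which is zero by Lemma~\ref{lemma:almost}\,(3). Hence $K$ is flat, and so is $B$.
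\end{proof}

\begin{lemma}
\label{lemma:depth}
Assume $(\dagger)$. If $G$ is generated by pseudoreflections, and $H^j_\frakm(K)=0$ for $j<n$, then $C$ is flat over $B$.
\end{lemma}

\begin{proof}
Set $E:=H^n_\frakm(B)$, so that $\RG_\frakm(B)=E[-n]$, and set
\[
X_r:=E\Lotimes_AK_r\ \cong\ \RG_\frakm(N_r)[n].
\]
By Lemma~\ref{lemma:almost}\,(1), the modules $H^j_\frakm(C)=H^j_\frakm(N)$ with $j<n$ are $\kappa$-vector spaces. Let $i$ be the least $j<n$ for which this module is nonzero, and set $i:=n$ if there is none.

\emph{Step 1: We have $i\ge2$.} Set $C':=\Gamma(U,C)$. Since $\Gamma(U,B)=B$, this is a perfect ring with
\[
C\subseteq C'\subseteq\Map(G,B).
\]
In particular, $H^0_\frakm(C)=0$ and $H^1_\frakm(C)=C'/C$. Height one primes lie over $U$, so the congruences \eqref{equation:congruence} for these primes hold for elements of $C'$ as well. As $G$ is generated by pseudoreflections, each $z\in C'$ is constant modulo the maximal ideal of $B$. The ring $\Map(G,B)$ is integral over $C'$, so $C'$ is local with residue field $\kappa$. Since $C'/\frakm C'$ is perfect and integral over $\kappa$, it equals $\kappa$. Thus $C'=A+\frakm C'$. But $\frakm$ kills $C'/C$, so $C'=C$.

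\emph{Step 2: Let $M$ be a $B$-module and $t\ge1$. If $\Tor^B_{t+a}(M,\kappa)=0$ for $i\le a<n$, then $\Tor^B_t(M,N)=0$.} Since $N$ is flat on $U$, the complex $\RG(U,M\Lotimes_BN)$ has no cohomology in negative degrees. Hence
\[
\Tor^B_t(M,N)\ \cong\ H^{-t}\big(M\Lotimes_B\RG_\frakm(N)\big),
\]
and this is filtered by subquotients of the modules $\Tor^B_{t+a}(M,H^a_\frakm(N))$ for $i\le a\le n$. Those with $a<n$ vanish by hypothesis, and the one with $a=n$ vanishes since $t+n$ exceeds the weak global dimension of $B$.

If $i=n$, then Step 2 shows that $N$ is flat, as desired. Suppose then that $i<n$.

\emph{Step 3: We have $H^j_\frakm(N_r)=0$ for $j\le i$ and $r\ge2$.} It suffices to prove that the vanishing of $H^j_\frakm(N_r)$ for $j<i$, which holds when $r=1$, implies that of $H^j_\frakm(N_{r+1})$ for $j\le i$. The hypothesis says that $H^{-t}(X_r)=0$ for $t>n-i$. By Lemma~\ref{lemma:almost}\,(3), the $B$-module $M:=H^0(X_r)$ has $\Tor^B_s(M,\kappa)=0$ for $s\ge n-i+2$. By Step 1, this includes all $s\ge n$. By Lemma~\ref{lemma:almost}\,(2) we have $X_{r+1}\cong M\Lotimes_AK\cong M\Lotimes_BN$, so Step 2 gives
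\[
H^{n-t}_\frakm(N_{r+1})\ \cong\ \Tor^B_t(M,N)\ =\ 0\qquad\text{ for }t\ge n-i.
\]

\emph{Step 4.} By Step 3 and \eqref{equation:triangle}, the maps $H^{j-1}_\frakm(K_{r+1})\to H^j_\frakm(K_r)$ are surjective for $j\le i$ and $r\ge2$. Thus $H^i_\frakm(K_2)$ is a quotient of $H^{-n}_\frakm(K_{n+i+2})$. The latter is zero, since no $K_r$ has cohomology in degrees $\le-n$, by Lemma~\ref{lemma:almost}\,(3). The exact sequence
\[
H^i_\frakm(K)\to H^i_\frakm(N)\to H^i_\frakm(K_2)
\]
now gives $H^i_\frakm(N)=0$, contradicting the choice of $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:flat}]
The implication (1)$\implies$(4) is base change, and (2)$\implies$(3) is part of Lemma~\ref{lemma:psi}.

Assume (1). Then $R$ is $D$-simple by Lemma~\ref{lemma:psi}. Let $\varepsilon$ be the characteristic function of~$W$. By Lemma~\ref{lemma:idempotent}, the ideal $\{u\in S\mid u\varepsilon\in C\}$ lies in no height one prime. If it is proper, it contains a regular sequence $u,v$. As $C$ is flat over $S$, the relation $v(u\varepsilon)=u(v\varepsilon)$ then gives $u\varepsilon\in uC$. In either case $\varepsilon\in C$, and \eqref{equation:congruence} for the prime $\frakn$ forces $W=G$. This proves (2).

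Lastly, assume (3) or (4), and suppose (1) fails. Choose $\frakp$ minimal such that $B_\frakp$ is not flat over $A_\frakp$. It has height at least two, since torsion-free modules over valuation rings are flat. Henselize at a prime $\frakq$ over $\frakp$. Then $(\dagger)$ holds, and $B$ is still not flat over $A$. If (4) held originally, it still holds, since the new $C$ is a direct factor of a base change of the old one. If (3) held originally, then the new group $G_\frakq$ is generated by pseudoreflections by Lemma~\ref{lemma:artin:schreier}. Moreover, the maps $H^j_\frakm(A)\to H^j_\frakm(B)$ are injective, so $H^j_\frakm(K)=0$ for $j<n$, and Lemma~\ref{lemma:depth} gives (4). In both cases Lemma~\ref{lemma:descent} yields a contradiction.
\end{proof}

\section{Coset complexes of parabolic subgroups}
\label{section:cosets}

In the linear case, $C$ is the perfection of the coordinate ring of a subspace arrangement. The following Mayer-Vietoris computation is a version, for perfect rings, of those in \cite{AGZ, DJ}.

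\begin{theorem}
\label{theorem:cosets}
In the linear case, $C$ is flat over $B$ if and only if $G$ is $p$-spherical.
\end{theorem}

\begin{proof}
For a parabolic subgroup $P$, set $c(P):=\codim V^P$ and $B_P:=k[V^P]_\perf$. By Lemma~\ref{lemma:perfect}\,(2), the $B$-module $B_P$ has flat dimension at most $c(P)$. For a nonempty subset $T$ of~$G$, let $P(T)$ be the smallest parabolic subgroup containing $gh^{-1}$ for all $g,h\in T$. Then $T$ lies in a unique right coset of $P(T)$.

Let $\fraka_g$ be the kernel of evaluation at $g$ on $C\subseteq\Map(G,B)$. The ring $C/\sum_{g\in T}\fraka_g$ is perfect, and is the quotient of $B$ by the elements $g(b)-h(b)$ with $g,h\in T$. Hence it equals $B_{P(T)}$. By Lemma~\ref{lemma:perfect}\,(3), $C$ is quasi-isomorphic to the \v Cech complex $\mathcal C$ with
\[
\mathcal C^t\ =\ \bigoplus_{|T|=t+1}B_{P(T)}\qquad\text{ for }t\ge0.
\]
For each $c$, the terms with $c(P(T))\ge c$ form a subcomplex. The associated graded complex is a direct sum indexed by the right cosets of the parabolic subgroups. The summand for a coset of $P$ is $B_P$ tensored with the $\FFp$-cochain complex of the full simplex on $P$ relative to $\Sigma(P)$. It is therefore quasi-isomorphic to
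\begin{equation}
\label{equation:pieces}
\bigoplus_tB_P\otimes_{\FFp}\widetilde H^{t-1}(\Sigma(P),\FFp)[-t],
\end{equation}
where $\Sigma(1)$ is empty and has $\widetilde H^{-1}=\FFp$.

If $G$ is $p$-spherical, only terms with $t\ge c(P)$ occur. For each $B$-module $M$, the complex $M\Lotimes_B\mathcal C$ then has no cohomology in negative degrees, so $C$ is flat.

Otherwise, let $P$ be minimal such that \eqref{equation:pieces} has a nonzero term with $t<c(P)$. Localize at the ideal $\frakq$ of $V^P$, and let $\kappa$ be the residue field of $S_\frakq$. Only parabolic subgroups $Q\subseteq P$ now contribute, and the terms with $Q=P$ form a subcomplex $\mathcal C'$ of $\mathcal C_\frakq$. By minimality, $\kappa\Lotimes_S(\mathcal C_\frakq/\mathcal C')$ has no cohomology in negative degrees. Since $(B_P)_\frakq$ is a nonzero $\kappa$-vector space and $S_\frakq$ is regular of dimension $c(P)$, the complex $\kappa\Lotimes_S\mathcal C'$ has nonzero cohomology in degree $t-c(P)<0$. This injects into $\Tor^S_{c(P)-t}(\kappa,C)$. Hence $C$ is not flat over $S$, nor over~$B$.
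\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:CST} and Theorem~\ref{theorem:main}\,(1)]
Theorem~\ref{theorem:CST} is the combination of Theorems~\ref{theorem:flat} and~\ref{theorem:cosets}. Applying it to $W$, and using Lemma~\ref{lemma:reduction}, gives Theorem~\ref{theorem:main}\,(1).
\end{proof}

\begin{remark}
The same conditions control tight closure. If they hold, take $\psi$ as in Lemma~\ref{lemma:psi}. Each ideal $I$ of $R$ has $I^*=IS\cap R\subseteq IR^{1/q}$, so $(I^*)^{[q]}=I^{[q]}$ for one $q$ independent of $I$.
\end{remark}

\section{Simplicity and Frobenius summands}
\label{section:simple}

\begin{theorem}
\label{theorem:simple}
In both the linear and the local case, the following are equivalent:
\begin{enumerate}[\quad\rm(1)]
\item $D(R)$ is a simple ring.
\item For some $q$, equivalently for all large $q$, the $R$-module $R^{1/q}$ is a summand of a finite free $S$-module.
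\item $R$ is $D$-simple, and $S^W$ is Cohen-Macaulay.
\end{enumerate}
\end{theorem}

That a simple ring of differential operators forces the Cohen-Macaulay property is an observation of Van den Bergh \cite{VdB}. For the converse direction, we use the following instance of the ghost lemma \cite{Kelly}. Set $n:=\dim S$.

\begin{lemma}
\label{lemma:ghost}
Let $M_0\to M_1\to\cdots\to M_n$ be maps of finitely generated $S$-modules, each inducing zero on $\Ext^j_S(-,S)$ for all $j\ge1$. Then $M_0\to M_n$ factors through a finite free $S$-module.
\end{lemma}

\begin{proof}
Let $Y_i$ be the $S$-dual of a finite free resolution of $M_i$ of length at most $n$. For $i\ge1$, the map $\tau^{\le i}Y_i\to\tau^{\le i}Y_{i-1}$ is zero on $H^i$, so in the derived category it factors through $\tau^{\le i-1}Y_{i-1}$. Hence $Y_n\to Y_0$ factors through the module $H^0(Y_0)$. Since $Y_n$ is a bounded complex of free modules in degrees $\ge0$, a morphism from $Y_n$ to a module is given by a chain map, and factors through the projection $Y_n\to Y_n^0$. Now dualize.
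\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:simple}]
If (2) holds for one $q$, it holds for all larger $q$ by taking roots, since $S^{1/p}$ is free over $S$. Let $\mathcal I$ be the set of operators in $D(R)$ that, for some $q$ and $m$, are compositions of $R^q$-linear maps $R\to S^{\oplus m}\to R$. This is a nonzero two-sided ideal, and (2) says that $1\in\mathcal I$. Thus (1) implies (2).

For (2)$\implies$(1), we show that each nonzero two-sided ideal $\mathcal J$ contains $\mathcal I$. Consider sums of compositions
\[
S\to R\xrightarrow{\ \delta\ }R\to S,
\]
where $\delta\in\mathcal J$ and the outer maps are linear over some $R^q$. These form a two-sided ideal $\mathcal J'$ of the ring $\bigcup_q\End_{R^q}(S)$, which contains $D(S)$. Choose a nonzero $c\in\mathcal J\cap R$, and a nonzero $c'\in R$ such that multiplication by $c'$ on $S$ factors through a finite free $R$-module. Then $cc'\in\mathcal J'$. Since $D(S)$ is simple, $\mathcal J'$ contains the identity of $S$, and so $\mathcal I\subseteq\mathcal J$.

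Assume (1) and (2). If $I$ is a nonzero $D(R)$-stable ideal of $R$, the annihilator of $R/I$ is a nonzero two-sided ideal of $D(R)$, so $I=R$. Next, apply $(R'\otimes_R-)^{**}$ to the splitting in (2), where $R'=S^W$. By \eqref{equation:etale}, the $R'$-module ${R'}^{1/q}$ is a summand of a finite free $S$-module, so $R'$ is Cohen-Macaulay. This proves (3).

Lastly, assume (3). By Lemma~\ref{lemma:reduction}, the ring $R'$ is $D$-simple and $R^{1/q}$ is a summand of ${R'}^{1/q}$. It therefore suffices to prove (2) when $G=W$. Then $B$ is flat over $A$ by Theorem~\ref{theorem:flat}, so $S\otimes_RA\to B$ factors through a finite free $A$-module. Hence, for large $q$, the inclusion $S\subseteq S^{1/q}$ is a composition
\[
S\xrightarrow{\ \alpha\ }(R^{1/q})^{\oplus m}\xrightarrow{\ \beta\ }S^{1/q},
\]
where $\alpha$ is $R$-linear and $\beta$ is $R^{1/q}$-linear. Take $q$ large enough that there is also a map $\psi\colon S\to R^{1/q}$ as in Lemma~\ref{lemma:psi}. Set
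\[
T:=R^{1/q^{n+1}}\qquad\text{ and }\qquad M_i:=S^{1/q^i}\otimes_{R^{1/q^i}}T\quad\text{ for }0\le i\le n.
\]
The $q^i$th roots of $\alpha$ and $\beta$ factor the natural $S$-linear map $M_i\to M_{i+1}$ through $T^{\oplus m}$, by $R$-linear maps. As $T$ is Cohen-Macaulay, $M_i\to M_{i+1}$ is zero on local cohomology in degrees below $n$, at each maximal ideal of $R$, and hence at each maximal ideal of $S$. By local duality, it is zero on $\Ext^j_S(-,S)$ for $j\ge1$. So $M_0\to M_n$ factors through a finite free $S$-module, by Lemma~\ref{lemma:ghost}. But the identity of $T$ is the $R$-linear composition
\[
T\to M_0\to M_n\to T,
\]
where the first map is $x\mapsto1\otimes x$, and the last is $s\otimes x\mapsto\psi^{1/q^n}(s)\,x$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}\,(2) and (3)]
The equivalences follow from Theorem~\ref{theorem:simple} and Theorem~\ref{theorem:main}\,(1). Suppose they hold, and complete at the homogeneous maximal ideal. By the Krull-Schmidt theorem, for large $q$ each indecomposable summand of $\widehat R^{1/q}$ is one of the finitely many indecomposable summands of $\widehat S$. Thus $\widehat R$ has FFRT, which is equivalent to $R$ having FFRT in the graded sense \cite[\S2]{HS}.
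\end{proof}

\section{Examples}
\label{section:examples}

We begin with a case where the criterion reduces to computing one index. Its hypothesis holds whenever $\dim V\le3$, since a $p$-group fixes a nonzero vector.

\begin{corollary}
\label{corollary:codim:two}
Suppose the fixed space of a Sylow $p$-subgroup of $G\subset\GL(V)$ has codimension at most two. Let $Q$ be the pointwise stabilizer of this space, and $Q_0$ the subgroup generated by the pseudoreflections in $Q$. Then
\[
D(R)\text{ is simple}\quad\iff\quad R\text{ is $D$-simple}\quad\iff\quad p\nmid[Q:Q_0].
\]
\end{corollary}

\begin{proof}
If $R$ is $D$-simple, then $W$ is $p$-spherical, so its parabolic subgroup $Q\cap W$ equals $Q_0$. Hence $[Q:Q_0]$ divides $[G:W]$, which is prime to $p$.

The group $Q_0$ is always $p$-spherical, as only conditions with $j\le0$ arise. Moreover, $S^{Q_0}$ is Cohen-Macaulay, since its depth is at least $\min\{\dim V,\ \dim V^{Q_0}+2\}$ by \cite{ES}. Thus $Q_0$ satisfies Theorem~\ref{theorem:simple}\,(2). If $p\nmid[Q:Q_0]$, then $p\nmid[G:Q_0]$, so $R$ is a summand of $S^{Q_0}$, and $G$ satisfies that condition as well.
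\end{proof}

\begin{example}
The group of order $p^3$ in \cite[Example~5.2]{HS} is generated by transvections, and its fixed locus in $\Spec S$ has codimension two. Its invariant ring is not $F$-pure. By Corollary~\ref{corollary:codim:two}, it has a simple ring of differential operators and FFRT. The same holds for every group generated by pseudoreflections with $\codim V^G\le2$, over any perfect field.

On the other hand, if $V$ is a permutation representation, then $W$ is generated by transpositions and $S^W$ is a polynomial ring. So $D(R)$ is simple if and only if $p\nmid[G:W]$, whereas $R$ always has FFRT by \cite[Theorem~4.1]{HS}.
\end{example}

\begin{example}
\label{example:higher}
We give a group whose parabolic subgroups are all generated by pseudoreflections, but whose invariant ring is not $D$-simple. Let $k$ be infinite and $m\ge2p+1$. Choose linear forms $\ell_1,\dots,\ell_m$ on $k^3$, any three of which are independent, and let $\ell\colon k^3\to k^m$ be the map that they define. Let $a\in\FFp^m$ act on $V:=k^3\oplus(k^m/\ell(k^3))$ by
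\[
(x,y)\ \longmapsto\ \big(x,\ y+(a_1\ell_1(x),\dots,a_m\ell_m(x))\big).
\]
If $a$ fixes $(x,y)$, there exists $x'\in k^3$ with $\ell_i(x'-a_ix)=0$ for each $i$. Three of the $a_i$ share a value $\alpha$, so $x'=\alpha x$, and $(a_i-\alpha)\ell_i(x)=0$ for each $i$. Hence $G:=\FFp^m/\langle(1,\dots,1)\rangle$ acts faithfully, with $\codim V^G=3$, and its proper parabolic subgroups are the images of the coordinate subgroups $\FFp^I$ with $|I|\le2$. The basis vectors $e_i$ act as transvections.

For an edge $(g,h)$ of $\Sigma(G)$, the element $h-g$ has a lift to $\FFp^m$ with at most two nonzero entries, and this lift is unique since $m\ge5$. Its first coordinate defines a $1$-cocycle on $\Sigma(G)$, which takes the value $1$ on the closed path
\[
0,\quad e_1,\quad e_1+e_2,\quad\dots,\quad e_1+\dots+e_m=0.
\]
Thus $H^1(\Sigma(G),\FFp)\neq0$, and $R$ is neither $D$-simple nor $F$-nilpotent.
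\end{example}

\begin{example}
\label{example:not:CM}
We give $D$-simple invariant rings for which $D(R)$ is not simple. Let $c\ge3$, and suppose $1,\alpha_1,\dots,\alpha_c\in k$ are linearly independent over $\FFp$. Set
\[
S:=k[x_1,\dots,x_c,y_1,\dots,y_c]\qquad\text{ and }\qquad x_0:=\alpha_1x_1+\dots+\alpha_cx_c.
\]
Let $a=(a_0,\dots,a_c)\in G:=\FFp^{c+1}$ fix each $x_i$, and send $y_i$ to $y_i+a_ix_i-a_0x_0$. The group is generated by transvections. A point is fixed by $a$ precisely when $a_0x_0,\dots,a_cx_c$ take a common value there. That value must be zero, since otherwise $1/a_0=\sum\alpha_i/a_i$. Any $c$ of the forms $x_0,\dots,x_c$ are independent. Hence the parabolic subgroups are $G$, with fixed space of codimension $c$, and the groups $\FFp^I$ for $|I|\le c-1$, with fixed space of codimension~$|I|$.

By the nerve theorem, $\Sigma(P)$ is homotopy equivalent to the poset of cosets in $P$ of smaller parabolic subgroups. Here a coset is specified by prescribing some of the coordinates. Let $J_r$ be the join of $r$ copies of the discrete set $\FFp$, which is $(r-2)$-connected. For $P=\FFp^I$, the poset is dual to the face poset of $J_{|I|}$. For $P=G$, it is dual to the poset of faces of $J_{c+1}$ with at least two vertices, so it has the homotopy type of $J_{c+1}$ with its vertices removed. The vertex links are copies of $J_c$, so this space has no reduced cohomology in degrees $\le c-2$. Thus $G$ is $p$-spherical, and $R$ is $D$-simple.

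It remains to see that $R$ is not Cohen-Macaulay. For $1\le i\le c$, set
\[
u_i:=x_i^{p-1}-x_0^{p-1}\qquad\text{ and }\qquad b_i:=y_i^p-x_i^{p-1}y_i.
\]
Then $a(b_i)-b_i=a_0x_0u_i$, so $t_{ij}:=u_ib_j-u_jb_i$ is invariant. By the choice of the $\alpha_i$, the forms $u_1,\dots,u_c$ vanish simultaneously only where $x_1=\dots=x_c=0$, so they are part of a homogeneous system of parameters for $R$. One has
\[
u_3t_{12}\ =\ u_2t_{13}-u_1t_{23}.
\]
If $R$ were Cohen-Macaulay, then $t_{12}=u_1f_2-u_2f_1$ for some $f_1,f_2\in R$. As $u_1$ and $u_2$ are coprime in $S$, this gives $b_1-f_1=u_1z$ with $z\in S$, and so $a(z)-z=a_0x_0$ for all $a\in G$. We may replace $z$ by its linear part. Taking $a$ with $a_0=0$ shows that $z$ involves none of the $y_i$, so $z$ is invariant, a contradiction.
\end{example}

\end{document}
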